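\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,width=160mm,top=25mm,bottom=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}
\title[Gaussian fluctuations of XY gradients]{Gaussian fluctuations of XY gradients at arbitrary temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Newman and Wu proved that the gradient field of the XY model in a bounded domain of $\Z^d$, $d\ge2$, is asymptotically Gaussian if the inverse temperature $\beta$ grows at least logarithmically with the domain. We bound the distance to the Gaussian law by $C/\beta$, uniformly in the domain. Thus any rate of growth suffices, as they conjectured. At every \emph{fixed} temperature we prove a Gaussian limit for their observable under free boundary conditions, and for the vorticity and the full spin current under Dirichlet boundary conditions.
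\end{abstract}
\maketitle

\section{Introduction}

The classical XY model on $\Z^d$, $d\ge2$, has an angle $\theta(x)\in\R/2\pi\Z$ at each vertex and the formal Hamiltonian
\[
H=-\sum_{x\sim y}\cos(\theta(x)-\theta(y)).
\]
Our subject is the large scale behavior of the increments of $\theta$ along edges.

The spin-wave approximation keeps only the quadratic part of the cosine. It predicts that $\sqrt\beta\,\theta$ resembles a Gaussian free field (GFF) when $\beta$ is large. Newman and Wu \cite{NW} confirmed this for the increments, tested against gradients of smooth functions, in domains of mesh $\eps$ with Dirichlet boundary conditions. They assumed that
\begin{equation}\label{rate}
\beta(\eps)-9d|\log\eps|\to\infty .
\end{equation}
This removes all vortices with high probability and allows a coupling with a convex gradient model. They conjectured that $\beta(\eps)\to\infty$ is enough, although vortices are then present on all scales of the domain.

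For $d=2$, power law decay at low temperature goes back to \cite{MS,FS}. Fixed temperature scaling limits are more recent. They include the discrete Gaussian model at high temperature \cite{BPR} and throughout its rough phase \cite{O1}, and the XY and Villain spin fields at sufficiently low temperature \cite{O1}. See also \cite{PW} for Villain correlations, and \cite{O2} for the critical XY spin field, which builds on companion work on the dual height function. For $d\ge3$, long range order was proved in \cite{FSS}, and low temperature two-point asymptotics for the Villain model in \cite{DW}. At arbitrary temperature, van Engelenburg and Lis \cite{EL} found an exact covariance identity for the spin current, and a planar central limit theorem for its sum along a path. As far as we know, these works do not give the limit of the angle increments outside the regime \eqref{rate}.

We prove the conjecture of \cite{NW}, with an error bound that does not involve $\eps$ and is sharp up to a factor $\sqrt{\log\beta}$. We then let $\beta$ be any fixed positive number, the critical value included. With free boundary conditions the observable of \cite{NW} still has a Gaussian limit. With Dirichlet boundary conditions we obtain the limit of the curl of the increments, and the limit of their sines against arbitrary vector fields. One natural case is not settled: the observable of \cite{NW} at fixed $\beta$ with Dirichlet boundary conditions. There we only get the bound $C/\beta$; see Section \ref{open}.

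The fixed temperature proof has three steps. One boundary condition minimizes variances; this bound is attained by constant test fields; and reflections produce further test fields that attain it. The closest earlier work is \cite[Section 2]{O1}, where a scheme of this kind (covariance minimality, saturation on rectangles, folded tests) is applied to linear statistics of the planar discrete Gaussian model, using the lattice inequalities of \cite{RS}. Here we need it in every dimension, for the cosine interaction, and for nonlinear observables. The main new tools are Proposition \ref{odd} and Lemma \ref{compare}. The latter extends the duplication argument of \cite{G,MMP}.

Section \ref{results} states the results. Section \ref{dual} derives variance bounds from duality, and Section \ref{low} applies them at low temperature. Section \ref{bc} compares boundary conditions, Section \ref{fixed} proves the fixed temperature theorems, and Section \ref{open} describes what remains.

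\section{Main Results}\label{results}

Orient the edges of $\Z^d$ in the positive coordinate directions, and write $\nabla\phi(b)=\phi(y)-\phi(x)$ for $b=(x,y)$. Let $\Lambda\subset\Z^d$ be finite. For \emph{Dirichlet} boundary conditions, $E(\Lambda)$ is the set of edges meeting $\Lambda$, and $\theta=0$ off $\Lambda$. For \emph{free} boundary conditions, $E(\Lambda)$ is the set of edges contained in $\Lambda$. In both cases $\la\cdot\ra=\la\cdot\ra_\Lambda$ denotes expectation under the probability measure proportional to
\[
\exp\Big[\beta\sum_{b\in E(\Lambda)}\cos\eta_b\Big]\prod_{x\in\Lambda}d\theta(x),
\]
where $\eta_b\in[-\pi,\pi)$ is the representative of $\nabla\theta(b)$. Each edge is counted once. For an odd function $f$ and a real function $h$ on edges, put
\[
X_f(h)=\sum_{b\in E(\Lambda)}h_bf(\eta_b),\qquad X(h)=\sum_{b\in E(\Lambda)}h_b\eta_b,\qquad \|h\|^2=\sum_{b\in E(\Lambda)} h_b^2 .
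\]
These sums are centered, by the symmetry $\theta\to-\theta$. Let $d_W$ be the Wasserstein distance, defined by $1$-Lipschitz test functions, and let $Z$ be a standard normal variable.

\begin{theorem}\label{T1}
There are positive constants $\ell_0,\beta_0,c,C$, depending only on $d$, with the following property. Take any finite $\Lambda$ and either boundary condition. Let $\phi$ be supported at distance at least $\ell_0$ from $\Lambda^c$, with $\|\nabla\phi\|=1$. Then
\[
d_W\big(\sqrt\beta X(\nabla\phi),Z\big)\le \frac C\beta\quad(\beta\ge1),\qquad
d_W\big(\sqrt\beta X(\nabla\phi),Z\big)\ge \frac c{\beta\sqrt{\log\beta}}\quad(\beta\ge\beta_0).
\]
\end{theorem}

From now on $D\subset\R^d$ is a bounded open set with Lipschitz boundary, and $\|\cdot\|_D$ is the norm of $L^2(D)$. A family $\Lambda_\eps$ \emph{approximates} $D$ if $\eps\Lambda_\eps$ and $D\cap\eps\Z^d$ differ only within distance $o(1)$ of $\partial D$. We write $\partial\varphi$ for the continuum gradient and set $\varphi_\eps(x)=\eps^{d/2-1}\varphi(\eps x)$. The observable of \cite{NW} is $\sqrt\beta X(\nabla\varphi_\eps)$.

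\begin{corollary}\label{C2}
Let $\Lambda_\eps$ approximate $D$, with either boundary condition, and let $0\ne\varphi\in C_c^\infty(D)$. If $\beta(\eps)\to\infty$, then
\[
\sqrt{\beta(\eps)}\,X(\nabla\varphi_\eps)\Rightarrow N\big(0,\|\partial\varphi\|_D^2\big).
\]
Conversely, if $\beta(\eps)\ge\beta_0$ and this convergence holds, then $\beta(\eps)\to\infty$.
\end{corollary}

We turn to fixed $\beta$. For a vector field $h\in L^2_{\rm loc}(\R^d;\R^d)$ and an edge $b$ parallel to $e_i$, let $h^\eps_b$ be $\eps^{d/2}$ times the average of $h_i$ over the cube of side $\eps$ centered at the midpoint of $\eps b$. This map is a contraction from $L^2$ to $\ell^2$. Fields on $D$ are extended by zero.

\begin{theorem}\label{T3}
Let $d\ge2$, $\beta>0$, and let $f\in L^2(-\pi,\pi)$ be odd. There are constants $v_{\rm F},v_{\rm D}\in[0,\infty)$, depending only on $d,\beta,f$, such that the following hold for every $D$ and every family $\Lambda_\eps$ approximating it.
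\begin{enumerate}
\item[(i)] With free boundary conditions, for every $\varphi\in C_c^\infty(D)$,
\[X_f(\nabla\varphi_\eps)\Rightarrow N\big(0,v_{\rm F}\|\partial\varphi\|_D^2\big).\]
\item[(ii)] With Dirichlet boundary conditions, for every divergence free $h\in C_c^\infty(D;\R^d)$,
\[X_f(h^\eps)\Rightarrow N\big(0,v_{\rm D}\|h\|_D^2\big).\]
\end{enumerate}
The variances converge as well. For $f(s)=s$ both constants are positive.
\end{theorem}

For $f(s)=s$, Theorem \ref{T1} gives $\beta v_{\rm F}=1+O(1/\beta)$. The sum of $\eta$ around a plaquette is $2\pi$ times its vortex charge, so (ii) says that the vortex field converges to the curl of a white noise.

For the spin current $\beta\sin\eta$, which is asymptotically equivalent to $\beta\eta$ as $\beta\to\infty$, we can allow all test fields. Let $n$ be the dual integer flow defined in Section \ref{dual}. Let $\Pi$ be the orthogonal projection of $L^2(D;\R^d)$ onto $\{\partial\varphi:\varphi\in H_0^1(D)\}$.

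\begin{theorem}\label{T4}
Let $d\ge2$, $\beta>0$, and take Dirichlet boundary conditions. The limits
\[
a=\lim_{\Lambda\uparrow\Z^d}\la\cos\eta_b\ra_\Lambda,\qquad
\kappa=\lim_{L\to\infty}L^{-d}\,\E_{\{1,\dots,L\}^d}\Big(\sum_{b\parallel e_1}n_b\Big)^2
\]
exist, and $0\le\kappa\le\beta a$. If $\R^d\setminus\overline D$ is connected and $\Lambda_\eps$ approximates $D$, then for every $h\in L^2(D;\R^d)$,
\begin{align*}
\beta X_{\sin}(h^\eps)&\Rightarrow N\big(0,(\beta a-\kappa)\|h\|_D^2+\kappa\|\Pi h\|_D^2\big),\\
\sum_b h^\eps_bn_b&\Rightarrow N\big(0,\kappa\|h-\Pi h\|_D^2\big).
\end{align*}
\end{theorem}

The constant $\kappa$ is the helicity modulus. The limiting spin current is a white noise plus $\sqrt\kappa$ times the gradient of an independent Dirichlet GFF. For $d=2$ the last statement concerns the dual height function; it is the XY counterpart of the rectangle limits in \cite{O1}, and we claim no priority for that special case. By linearity, all the limits above hold jointly for finitely many test functions.

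\section{Duality and variance estimates}\label{dual}

This section applies to both boundary conditions, and constants depend only on $d$.

\subsection{The current representation}

Write $w(s)=e^{\beta\cos s}=\sum_{m\in\Z}I_me^{ims}$, where $I_m=I_m(\beta)>0$ are the modified Bessel functions. Let $N_b=(N_b^+,N_b^-)$, $b\in E(\Lambda)$, be independent Poisson variables of mean $\beta/2$, conditioned on $n_b=N_b^+-N_b^-$ having zero divergence at every vertex of $\Lambda$. We denote their expectation by $\E$. The law of $n$ is proportional to $\prod_bI_{n_b}$ on such flows.

Let $P(z,\bar z)$ be a polynomial in two independent variables, and write $P(s)$ for its value at $(e^{is},e^{-is})$. Define $\widehat P$ by the linear rule
\[
z^j\bar z^k\mapsto(2/\beta)^{j+k}(N^+)_j(N^-)_k ,
\]
where $(N)_j$ is the falling factorial. Expanding $w=e^{\beta z/2}e^{\beta\bar z/2}$ on each edge and integrating over $\theta$ gives
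\begin{equation}\label{duality}
\Big\la\prod_bP_b(\eta_b)\Big\ra=\E\prod_b\widehat P_b(N_b).
\end{equation}
Every polynomial in $N^\pm$ is of the form $\widehat P$. Hence, at fixed $\beta$, each moment of $N_b$ is bounded uniformly in $\Lambda$ and $b$. The product rule for falling factorials gives $(\widehat P)^2=\widehat{P\star P}$, where
\begin{equation}\label{star}
P\star P=\sum_{j,k\ge0}\frac{(2/\beta)^{j+k}}{j!\,k!}\,z^j\bar z^k\,(\partial_z^j\partial_{\bar z}^kP)^2 .
\end{equation}

An odd real trigonometric polynomial can be written as $f(s)=\sin s\cdot f_0(1-\cos s)$, with $f_0$ a polynomial. We associate with it
\[
P=\frac{z-\bar z}2\,f_0\Big(\frac{(1-z)(1-\bar z)}2\Big),\qquad g=\widehat P,\qquad Y(h)=\sum_bh_bg(N_b).
\]
Then $f=-iP$ on the circle, and $g$ is real and changes sign when $N^+$ and $N^-$ are exchanged. By \eqref{duality},
\begin{equation}\label{offdiag}
\la f(\eta_b)f(\eta_{b'})\ra=-\E\, g(N_b)g(N_{b'})\qquad(b\ne b').
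\end{equation}
Adding the diagonal terms, we get
\begin{equation}\label{cov}
\la X_f(h)^2\ra+\E\, Y(h)^2=\sum_bh_b^2\la p(\eta_b)\ra,\qquad p=P\star P-P^2 .
\end{equation}
The polynomial $p$ is symmetric, so $p(s)$ is a cosine polynomial. For $f=\sin$ we have $g=n/\beta$ and $p(s)=\beta^{-1}\cos s$, and \eqref{cov} is the covariance identity of \cite{EL}.

\subsection{A single edge}

\begin{lemma}\label{density}
The density of $\eta_b$ satisfies $\rho_b(s)\le C\sqrt{1+\beta}\,e^{-\beta(1-\cos s)}$.
\end{lemma}

\begin{proof}
Let $x\in\Lambda$ be an endpoint of $b$. Given the other spins, $\theta(x)$ has a von Mises law with parameter at most $2d\beta$. Hence $\rho_b\le C\sqrt{1+\beta}$. Moreover $\rho_b$ is proportional to $w\nu$, where $\nu$ is the density of $\eta_b$ when the factor $w(\eta_b)$ is deleted. The function $\nu$ is smooth, and its Fourier coefficients are nonnegative by the current expansion. So $\nu\le\nu(0)$, and $\rho_b(s)\le\rho_b(0)w(s)/w(0)$.
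\end{proof}

In particular, for $\beta\ge1$,
\begin{equation}\label{moments}
\la|\eta_b|^m\ra\le C_m\beta^{-m/2},\qquad c/\beta\le\la1-\cos\eta_b\ra\le C/\beta .
\end{equation}

\subsection{Arbitrary odd functions}

The function $f(s)=s$ jumps at $\pi$, so \eqref{cov} does not apply to it. The next bound replaces the absence of vortices.

\begin{proposition}\label{odd}
There are $\ell_1=\ell_1(d)$ and $K(\beta)<\infty$, with $K(\beta)\le C\beta^{3/2}$ for $\beta\ge1$, such that
\[
\la X_f(h)^2\ra\le K(\beta)\,\|h\|^2\int_{-\pi}^\pi f(s)^2e^{-\beta(1-\cos s)}\,ds
\]
for all odd $f\in L^2$ and all $h$ supported at distance at least $\ell_1$ from $\Lambda^c$.
\end{proposition}

The idea is to spread each Fourier mode $e^{ik\eta_b}$ over a box, along a nonlinear electrical flow. Let $b_0=(0,e_1)$, let $B=\{|x|_\infty\le\ell\}$, and let $B^*$ be the set of edges contained in $B$. A \emph{flow of strength $k$} is a function $j$ on $B^*$ with $\sum_bj_b\nabla\phi(b)=k\nabla\phi(b_0)$ for all $\phi$.

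\begin{lemma}\label{flows}
For a suitable $\ell=\ell(d)$ there are integer flows $j^k$ of strength $k$, $k\in\Z\setminus\{0\}$, such that whenever $B\subset\Lambda$ the variables $G_k=\prod_{b\in B^*}I_{n_b-j^k_b}/I_{n_b}$ satisfy
\[\sum_{k\ne0}(\E G_k^2)^{1/2}\le K_1(\beta)<\infty .\]
Here $K_1(\beta)\le C\sqrt\beta$ for $\beta\ge1$.
\end{lemma}

\begin{proof}
Taking $j^{-k}=-j^k$, we may assume $k>0$. Put $s=k/\beta$ and
\[\mathcal E(\psi)=\sum_{b\in B^*}(\cosh\nabla\psi(b)-1).\]
Let $\psi$ maximize $s\nabla\psi(b_0)-\mathcal E(\psi)$; it is unique up to a constant. Write $t=\nabla\psi(b_0)>0$ and $\mathcal E=\mathcal E(\psi)$. By truncation, $\psi(0)\le\psi\le\psi(e_1)$. Stationarity says that $J=\sinh\nabla\psi$ is a flow of strength $s$. Its divergence at $0$ gives $|J_b|\le\sinh t\le s\le2d\sinh t$. In particular
\begin{equation}\label{Elow}
\mathcal E\ge\cosh t-1\ge c\min(s,s^2).
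\end{equation}

\emph{Step 1.} We claim that, if $\ell$ is large enough independently of $s$, there is $\psi'$ vanishing on $\{|x|_\infty\ge\ell\}$ with $\nabla\psi'(b_0)=t$ and $\mathcal E(\psi')\le\frac32\mathcal E$.

The function $\frac t2(1_{e_1}-1_0)$ has energy $\cosh t-1+(4d-2)(\cosh\frac t2-1)$. It therefore works for $t\ge t_0(d)$. Suppose that $t\le t_0$, and take $\ell=2\cdot4^m$. One of the $m$ disjoint annuli $A=\{r\le|x|_\infty\le2r\}$, $r=4,\dots,4^m$, satisfies $\sum_{b\subset A}|\nabla\psi(b)|^2\le2\mathcal E/m$. Let $\bar\psi$ be the mean of $\psi$ on $A$, let $\chi(x)=\min(1,(2-|x|_\infty/r)^+)$, and set $\psi'=\chi(\psi-\bar\psi)$. On edges not contained in $A$, $\nabla\psi'$ equals $\nabla\psi$ or $0$. On edges in $A$ we have $|\nabla\psi'|\le2t_0$, and the Poincar\'e inequality on $A$ gives $\sum_{b\subset A}|\nabla\psi'|^2\le C\sum_{b\subset A}|\nabla\psi|^2$. Hence $\mathcal E(\psi')\le(1+C(t_0,d)/m)\mathcal E$, and the claim follows for large $m$.

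We now shift the contours by $\theta\to\theta+i\psi'$, as in \cite{MS}. Since $\operatorname{Re}\cos(\eta+iu)\le\cos\eta+\cosh u-1$, this gives
\begin{equation}\label{shift}
\la e^{2ik\eta_{b_0}}\ra\le\exp\big(-2\beta st+\tfrac32\beta\mathcal E\big).
\end{equation}

\emph{Step 2.} By the integral flow theorem there is an integer flow $j=j^k$ of strength $k$ with $|j_b-\beta J_b|\le1$. We use the bound $I_m/I_{m-1}\ge e^{-\arsinh(m/\beta)}$, $m\ge1$, of \cite{Am}. With $L(x)=\int_0^x\arsinh$, it gives
\[
\log(I_0/I_{j_b})\le\beta L(|J_b|+2/\beta)\le\beta L(|J_b|)+2\arsinh(s+2/\beta).
\]
Since $L(\sinh u)=u\sinh u-\cosh u+1$, we have $\sum_bL(|J_b|)=st-\mathcal E$. Thus
\begin{equation}\label{cost}
\prod_{b\in B^*}(I_0/I_{j_b})^2\le(1+2s+4/\beta)^C\exp(2\beta st-2\beta\mathcal E).
\end{equation}

\emph{Step 3.} For integers $m,m'$,
\[
I_mI_{m'}=\frac1{4\pi^2}\iint e^{i(m+m')u}e^{-i(m-m')v}e^{2\beta\cos u\cos v}\,du\,dv .
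\]
The kernel $e^{2\beta\cos u\cos v}$ is positive semidefinite, so the Cauchy--Schwarz inequality gives $I_m^2I_{m'}^2\le I_{m+m'}I_{m-m'}I_0^2$. Take $m=n_b-j_b$ and $m'=j_b$ on each edge. Then
\[
\E G_k^2\le\prod_b\frac{I_0^2}{I_{j_b}^2}\;\E\prod_b\frac{I_{n_b-2j_b}}{I_{n_b}}
=\prod_b\frac{I_0^2}{I_{j_b}^2}\;\la e^{2ik\eta_{b_0}}\ra ,
\]
because $\sum_bj_b\eta_b=k\eta_{b_0}$ modulo $2\pi$. By \eqref{Elow}--\eqref{cost},
\[
\E G_k^2\le(1+2k/\beta+4/\beta)^C\exp\big(-c\min(k,k^2/\beta)\big).
\]
Summing the square roots over $k$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{odd}]
By Lemma \ref{density} and approximation, we may assume that $f$ is smooth and periodic. Write $fw=-i\sum_{k\ne0}c_ke^{iks}$. The $c_k$ are real, and $|c_k|\le I_0M$ with $M=\int|f|w/\int w$.

In the Boltzmann weight multiplied by $f(\eta_{b_0})$, replace $e^{ik\eta_{b_0}}$ by the equal quantity $\prod_be^{ij_b^k\eta_b}$, and expand the remaining factors $w$. The effect is to multiply the weight of the flow $n$ by $-i\gamma_{b_0}$, where
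\[
\gamma_{b_0}=\sum_kc_k\,\frac{1\{n_{b_0}=j^k_{b_0}\}}{I_{n_{b_0}}}\prod_{b\in B^*\setminus\{b_0\}}\frac{I_{n_b-j^k_b}}{I_{n_b}} .
\]
This is real. Since $1\{m=0\}\le I_m/I_0$, we have $|\gamma_{b_0}|\le M\sum_kG_k$, and so $\E\gamma_{b_0}^2\le M^2K_1(\beta)^2$.

Define $\gamma_b$ for other edges by symmetry. If the boxes around $b$ and $b'$ are disjoint, then $\la f(\eta_b)f(\eta_{b'})\ra=-\E\gamma_b\gamma_{b'}$. For a set $S$ of edges with pairwise disjoint boxes it follows that
\[
\la X_f(h1_S)^2\ra+\E\Big(\sum_{b\in S}h_b\gamma_b\Big)^2=\sum_{b\in S}h_b^2\big(\la f(\eta_b)^2\ra+\E\gamma_b^2\big).
\]
The support of $h$ splits into $C$ such sets. Finally, both $\la f(\eta_b)^2\ra$ and $M^2$ are at most $C\sqrt{1+\beta}\int f^2e^{-\beta(1-\cos s)}ds$.
\end{proof}

\section{Fluctuations at low temperature}\label{low}

Let $\phi$ be supported in $\Lambda$, and put $\partial_\phi=\sum_x\phi(x)\,\partial/\partial\theta(x)$. Integration by parts gives the local Ward identity (see \cite{AS})
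\begin{equation}\label{ward}
\beta\la X_{\sin}(\nabla\phi)F\ra=\la\partial_\phi F\ra\qquad(F\in C^1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $\ell_0=\ell_1+1$, and put
\[
h=\nabla\phi,\qquad S=\sqrt\beta X_{\sin}(h),\qquad \tilde X=\sqrt\beta X(h),\qquad T=\sum_bh_b^2\cos\eta_b\le1 .
\]
By \eqref{ward}, $\la S\psi(S)\ra=\la T\psi'(S)\ra$ for $\psi\in C^1$. The solution of Stein's equation for a $1$-Lipschitz test function is $C^1$ with $|\psi'|\le1$ \cite[Lemma 2.4]{CGS}. So $d_W(S,Z)\le\la1-T\ra\le C/\beta$, by \eqref{moments}.

On $[-\pi,\pi)$ write $s=\sin s+\frac13f_1(s)+f_2(s)$, where $f_1(s)=\sin s\,(1-\cos s)$ and $|f_2(s)|\le C|s|^5$. The polynomial $P$ associated with $f_1$ vanishes to order three at $(1,1)$. Hence \eqref{star} gives $|p(s)|\le C(s^2+1/\beta)^3$, and \eqref{cov} and \eqref{moments} give $\la X_{f_1}(h)^2\ra\le C\beta^{-3}$. Proposition \ref{odd} gives $\la X_{f_2}(h)^2\ra\le C\beta^{3/2}\beta^{-11/2}$. Therefore
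\begin{equation}\label{close}
\la(\tilde X-S)^2\ra\le C\beta^{-2},
\end{equation}
which proves the upper bound.

For the lower bound let $R=2\sqrt{\log\beta}$. Choose a smooth odd $\psi$ with $\psi(x)=x$ on $[-R,R]$, $0\le\psi'\le1$, $|\psi''|\le2$ and $|\psi|\le R+1$. Approximate $s$ by smooth periodic functions $f$ for which $1-f'$ is nonnegative and supported near $\pi$; necessarily $\int(1-f')=2\pi$. Applying \eqref{ward} to $\psi(\sqrt\beta X_f(h))$ and passing to the limit gives
\[
|\la S\psi(\tilde X)\ra-\la\psi'(\tilde X)\ra|\le2\pi\max_b\rho_b(\pi)\le Ce^{-\beta}.
\]
Let $F=1+\psi^2-2\psi'$. Since $\la S^2\ra=\la T\ra\le1-c/\beta$,
\[
0\le\la(S-\psi(\tilde X))^2\ra\le\la F(\tilde X)\ra-c/\beta+Ce^{-\beta}.
\]
On the other hand, Gaussian integration by parts shows that $F(Z)$ has the same mean as $(Z-\psi(Z))^2$, and this mean is at most $CR\beta^{-2}$. The function $F$ is $CR$-Lipschitz. Hence $CR\,d_W(\tilde X,Z)\ge c/(2\beta)$ for large $\beta$.
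\end{proof}

Corollary \ref{C2} follows by taking $\phi=\varphi_\eps/\|\nabla\varphi_\eps\|$. For its converse part, \eqref{close} bounds the second moments, so convergence in law implies convergence in $d_W$.

\section{Comparison of boundary conditions}\label{bc}

In this section and the next, $\beta>0$ is fixed and $f$ is an odd trigonometric polynomial, unless stated otherwise. Constants may depend on both. We treat two cases together:
\begin{itemize}
\item[(D)] Dirichlet boundary conditions, the spin variables, and $\xi_b=f(\eta_b)$;
\item[(F)] free boundary conditions, the current variables, and $\xi_b=g(N_b)$.
\end{itemize}
Let $\bE$ be the corresponding expectation in $\Lambda$. Put $\xi(h)=\sum_{b\in E(\Lambda)}h_b\xi_b$ and $V_\Lambda(h)=\bE\,\xi(h)^2$. By \eqref{cov}, $V_\Lambda(h)\le C\|h\|^2$.

\subsection{A variance inequality}

Let $\Lambda'\subset\Lambda$. Let $\G$ be generated by the spins outside $\Lambda'$ in case (D), and by the $N_b$ with $b\notin E(\Lambda')$ in case (F). Write $\la\cdot\ra_0=\la\cdot\ra_{\Lambda'}$.

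In case (D) the conditional law is the XY measure in $\Lambda'$ with some boundary values $\tau$; we call it $\la\cdot\ra_*$. In case (F) the conditioning prescribes the divergence of $n$ on $\Lambda'$. The conditional law then satisfies \eqref{duality} and \eqref{cov}, with $\la\cdot\ra$ replaced by
\[\la F\ra_*=\la Fe^{iq\cdot\theta}\ra_0/\la e^{iq\cdot\theta}\ra_0\]
for some $q\in\Z^{\Lambda'}$ with $\la e^{iq\cdot\theta}\ra_0>0$. In both cases, for $b\in E(\Lambda')$, the number $\la\cos k\eta_b\ra_*$ is real and has mean $\la\cos k\eta_b\ra_\Lambda$. Put
\[\Delta_{k,b}=\la\cos k\eta_b\ra_*-\la\cos k\eta_b\ra_0 .\]

\begin{lemma}\label{compare}
We have $\Delta_{k,b}\le0$ in case {\rm(D)} and $\Delta_{k,b}\ge0$ in case {\rm(F)}. Moreover there are $C$ and $m$ such that, for $h$ supported on $E(\Lambda')$,
\[
\Var(\xi(h)\mid\G)\ge V_{\Lambda'}(h)-C\sum_bh_b^2\sum_{k\le m}|\Delta_{k,b}| .
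\]
\end{lemma}

\begin{proof}
Consider the Hilbert space of power series in $(y_b)_{b\in E(\Lambda')}$ in which the monomials are orthogonal and $\|y^\alpha\|^2=\alpha!/(2\beta)^{|\alpha|}$. For an angle configuration $u$, set $x_b=\cos\nabla u(b)$ and $\Phi_u=\exp(2\beta\sum_bx_by_b)$. For a second configuration $v$, set $x_b'=\cos\nabla v(b)$. Let $\eta,\eta'$ be the increments of $\theta=u+v$ and $\theta'=u-v$. Then
\[
\mathcal K:=(\Phi_u,\Phi_v)=e^{2\beta\sum_bx_bx_b'}=\prod_bw(\eta_b)w(\eta'_b).
\]
Multiplication by $y_b$ acts on $\Phi_u$ as $(2\beta)^{-1}\partial/\partial x_b$. So Leibniz's rule gives, for real polynomials $A,\tilde A$,
\begin{equation}\label{leib}
\big(A(y_b)\Phi_u,\tilde A(y_{b'})\Phi_v\big)=\mathcal K\Big[A(x_b')\tilde A(x_{b'})+1_{b=b'}\sum_{j\ge1}\frac{A^{(j)}(x_b')\tilde A^{(j)}(x_b)}{j!\,(2\beta)^j}\Big].
\end{equation}

Write $f(s)=\sum_lc_l\sin ls$, and let $A_s(y)=2\sum_lc_l\sin(ls)T_l(y)$, where $T_l$ are the Chebyshev polynomials. Thus $A_s(\cos s')=f(s+s')+f(s-s')$. Define
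\[\Phi_u'=\sum_bh_bA_{\nabla u(b)}(y_b)\Phi_u .\]
Let $X,X'$ be the values of $X_f(h)$ at $\theta,\theta'$. By \eqref{leib},
\[
(\Phi_u',\Phi_v)=\mathcal K\,(X+X'),\qquad
(\Phi_u',\Phi_v')=\mathcal K\Big[X^2-X'^2+\sum_bh_b^2R(\nabla u(b),\nabla v(b))\Big],
\]
where
\[R(s,s')=\sum_{j\ge1}\frac{A_s^{(j)}(\cos s')\,A_{s'}^{(j)}(\cos s)}{j!\,(2\beta)^j}.\]
The function $R$ is symmetric and odd in each variable. It is also invariant under adding $\pi$ to both variables, because each factor in the $j$th term is then multiplied by $(-1)^j$. Hence it is a trigonometric polynomial in $\eta=s+s'$ and $\eta'=s-s'$, which is even in each of them and antisymmetric under their exchange:
\[
R=\sum_{0\le k,l\le m}r_{kl}\cos k\eta\cos l\eta',\qquad r_{kl}=-r_{lk}.
\]
If one of $\theta,\theta'$ is averaged with $\la\cdot\ra_*$ and the other with $\la\cdot\ra_0$, the mean of $\sum_bh_b^2R$ is therefore at most
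\[\mathrm{Err}=C\sum_bh_b^2\sum_{k\le m}|\Delta_{k,b}|\]
in absolute value.

Let $\Psi=\int\Phi_u\,\lambda(du)$ and $\Psi'=\int\Phi_u'\,\lambda(du)$. In case (D), $\lambda$ is Haar measure on the angles in $\Lambda'$, with $u=\tau/2$ outside. In case (F), it is $e^{iq\cdot u}$ times Haar measure. The map $(u,v)\mapsto(\theta,\theta')$ preserves Haar measure. So, under $\mathcal K\,\lambda(du)\bar\lambda(dv)/\|\Psi\|^2$, the pair $(\theta,\theta')$ is averaged with $\la\cdot\ra_*\otimes\la\cdot\ra_0$ in case (D), and with $\la\cdot\ra_0\otimes\la\cdot\ra_*$ in case (F).

The signs of $\Delta_{k,b}$ follow from $\|\int\sin(k\nabla u(b))\Phi_u\,\lambda(du)\|^2\ge0$ and the identity $2\sin ks\sin ks'=\cos k\eta'-\cos k\eta$. This part is the argument of \cite{G,MMP}.

Next, $\la X\ra_0=0$, so $|(\Psi',\Psi)|^2\le\|\Psi'\|^2\|\Psi\|^2$ becomes
\[
|\la X\ra_*|^2\le\pm\big(\la X^2\ra_*-\la X^2\ra_0\big)+\mathrm{Err},
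\]
with the plus sign in case (D) and the minus sign in case (F). In case (D) this is the assertion. In case (F) substitute
\[
\la X\ra_*=-i\E[Y(h)\mid\G],\qquad \la X^2\ra_*=\sum_bh_b^2\la p(\eta_b)\ra_*-\E[Y(h)^2\mid\G],
\]
and likewise for $\la X^2\ra_0$. The differences $\la p(\eta_b)\ra_*-\la p(\eta_b)\ra_0$ are absorbed in $\mathrm{Err}$ after increasing $C$ and $m$.
\end{proof}

\subsection{Decomposition into boxes}

Below, $\delta$ denotes a bounded function on $[0,\infty)$ that tends to zero at infinity; it may change from line to line.

Averaging the first part of Lemma \ref{compare} shows that $\la\cos k\eta_b\ra_\Lambda$ is monotone in $\Lambda$. It thus has a limit $a_k$ as $\Lambda\uparrow\Z^d$. This limit does not depend on $b$, but may depend on the case. Since $\Delta_{k,b}$ has a fixed sign,
\begin{equation}\label{local}
\bE|\Delta_{k,b}|+|\la\cos k\eta_b\ra_{\Lambda'}-a_k|\le\delta(\dist(b,\Z^d\setminus\Lambda')).
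\end{equation}

Let $\Lambda_1,\Lambda_2,\ldots\subset\Lambda$ be pairwise disjoint and nonadjacent, and let $\G$ be generated by the variables outside all of them. The different sets are conditionally independent. Lemma \ref{compare} therefore gives, for any $h$,
\begin{equation}\label{super}
\begin{gathered}
\Var(\xi(h)\mid\G)\ge\sum_iV_{\Lambda_i}(h)-\mathcal R,\\
\mathcal R\ge0,\qquad\bE\mathcal R\le\sum_i\sum_{b\in E(\Lambda_i)}h_b^2\,\delta(\dist(b,\Lambda_i^c)).
\end{gathered}
\end{equation}
Recall also that $V_\Lambda(h)\ge\bE\Var(\xi(h)\mid\G)$.

Let $B_\ell=\{1,\dots,\ell\}^d$. Identify $\mathbf c\in\R^d$ with the edge function equal to $\mathbf c_i$ on edges parallel to $e_i$. By the symmetries of the cube, $V_{B_\ell}(\mathbf c)=(\ell+1)^d\sigma_\ell^2|\mathbf c|^2$ for a bounded sequence $\sigma_\ell^2$. Pack $B_L$ with translates of $B_\ell$ by $(\ell+1)\Z^d$. Then \eqref{super} gives $\liminf_L\sigma_L^2\ge\sigma_\ell^2-\delta(\ell)$. Hence
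\[\sigma^2=\lim_{\ell\to\infty}\sigma_\ell^2\]
exists.

Now let $\Lambda_\eps$ approximate $D$, and let $h\in L^2_{\rm loc}$. Consider those translates $B$ of $B_\ell$ by $(\ell+1)\Z^d$ which lie in $\Lambda_\eps$. Let $\G_\ell$ be the associated $\sigma$-field, and let $r_b$ be the distance from $b$ to the complement of their union. Write $o_{\eps,\ell}(1)$ for a quantity that vanishes when first $\eps\to0$ and then $\ell\to\infty$. With $b$ ranging over $E(\Lambda_\eps)$,
\begin{equation}\label{riemann}
\max_b|h_b^\eps|\to0,\qquad\sum_BV_B(h^\eps)\to\sigma_\ell^2\|h\|_D^2,\qquad\sum_b(h_b^\eps)^2\delta(r_b)=o_{\eps,\ell}(1).
\end{equation}
For continuous $h$ these are statements about Riemann sums, and the general case follows by approximation in $L^2$. Combining \eqref{super} and \eqref{riemann}, we get
\begin{equation}\label{lower}
\bE\big(\sigma^2\|h\|_D^2-\Var(\xi(h^\eps)\mid\G_\ell)\big)^+=o_{\eps,\ell}(1),\qquad
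\liminf_{\eps\to0}V_{\Lambda_\eps}(h^\eps)\ge\sigma^2\|h\|_D^2 .
\end{equation}

\begin{lemma}\label{lln}
Let $A(z,\bar z)$ be a real symmetric polynomial, and put $\bar A=\lim_{\Lambda\uparrow\Z^d}\la A(\eta_b)\ra_\Lambda$. Let $\zeta_b=A(\eta_b)$ in case {\rm(D)} and $\zeta_b=\widehat A(N_b)$ in case {\rm(F)}. Then $\sum_b(h_b^\eps)^2\zeta_b\to\bar A\|h\|_D^2$ in $L^1$.
\end{lemma}

\begin{proof}
By conditional independence, the expected conditional variance of the sum given $\G_\ell$ is at most $C_\ell\sum_b(h^\eps_b)^4$, which tends to zero. By \eqref{local} and the uniform moment bounds, $\bE|\bE[\zeta_b\mid\G_\ell]-\bar A|\le\delta(r_b)$. Now apply \eqref{riemann}.
\end{proof}

\section{Fluctuations at fixed temperature}\label{fixed}

\subsection{Saturated fields}

Call $h\in L^2_{\rm loc}(\R^d;\R^d)$ \emph{saturated} if $V_{\Lambda_\eps}(h^\eps)\to\sigma^2\|h\|_D^2$ for every $D$ and every approximating family. Let $\mathcal N$ be the set of saturated fields.

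It suffices to check this for a sequence of cubes $Q$ exhausting $\R^d$, with one approximating family $Q_\eps$ for each. Indeed, let $\overline D\subset Q$, and let $\Lambda_\eps'$ consist of the points of $Q_\eps$ at distance at least two from $\Lambda_\eps$. This family approximates $Q\setminus\overline D$. By \eqref{super},
\[V_{Q_\eps}(h^\eps)\ge V_{\Lambda_\eps}(h^\eps)+V_{\Lambda'_\eps}(h^\eps)-o(1).\]
Both terms on the right obey the lower bound \eqref{lower}. So if the left side attains its lower bound, they attain theirs.

Let $H$ be one of the hyperplanes $\{x_i=0\}$ or $\{x_i=x_j\}$, let $H^+$ be one of its sides, and let $\Theta$ be the reflection in $H$. It acts on fields by $(\Theta h)(x)=\Theta(h(\Theta x))$.

\begin{lemma}\label{fold}
The set $\mathcal N$ is a closed subspace of $L^2_{\rm loc}$. It contains the constants, and is invariant under all translations and under the symmetries of $\Z^d$. If $h\in\mathcal N$, then the folded field $1_{H^+}(h\pm\Theta h)$ belongs to $\mathcal N$, where the sign is plus in case {\rm(D)} and minus in case {\rm(F)}.
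\end{lemma}

\begin{proof}
The quadratic forms $V_{\Lambda_\eps}(h^\eps)-\sigma^2\|h\|_D^2$ have nonnegative lower limits. The parallelogram law then shows that $\mathcal N$ is linear. Closedness follows from $V_\Lambda(h)\le C\|h\|^2$. The same bound gives translation invariance, on approximating a translation by elements of $\eps\Z^d$. Invariance under lattice symmetries is immediate, and constants are saturated by the definition of $\sigma^2$.

Let $k=1_{H^+}(h\pm\Theta h)$. Then $k\pm\Theta k=h\pm\Theta h\in\mathcal N$. Work in a cube $Q_\eps$ centered at the origin. Changing $k^\eps$ by $o(1)$ in $\ell^2$, we may assume that it is supported on edges strictly inside $H^+$. No edge joins the two open sides of $H$. Given the spins on $H$, the two sides are thus independent, and their laws are mirror images. Hence
\[\la X_f(k^\eps)X_f(\Theta k^\eps)\ra\ge0 .\]
By \eqref{offdiag}, the corresponding covariance for $Y$ has the opposite sign. In both cases, therefore,
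\[
2V_{Q_\eps}(k^\eps)\le V_{Q_\eps}\big((k\pm\Theta k)^\eps\big)+o(1)=2\sigma^2\|k\|_Q^2+o(1).
\]
Together with \eqref{lower}, this shows that $k\in\mathcal N$.
\end{proof}

\begin{proposition}\label{span}
In case {\rm(D)}, every divergence free field in $L^2(\R^d;\R^d)$ is saturated. In case {\rm(F)}, $\partial\varphi$ is saturated for every $\varphi\in C_c^\infty(\R^d)$.
\end{proposition}

\begin{proof}
Let
\[\Gamma(s,t)=1_{s>t}(s^+-t^+)=(s-t^+)^+ .\]
We have $\partial_s\Gamma=1_{s>0}1_{s>t}$, and so $-\partial_t(\partial_s+\partial_t)\partial_s\Gamma$ is the Dirac mass at the origin. Every function in $C_c^\infty(\R^2)$ is therefore the convolution of $\Gamma$ with a function in $C_c^\infty(\R^2)$. By Lemma \ref{fold}, $\mathcal N$ is preserved by such convolutions.

\emph{Case} (D). Let $\mathcal S$ be the set of $\psi$ for which $\partial_2\psi\,e_1-\partial_1\psi\,e_2\in\mathcal N$. It contains $x_1$. Folding successively in $\{x_i=0\}$, $i\ge3$, shows that it contains $Fx_1$, where $F=\prod_{i\ge3}1_{x_i>0}$. For $H=\{x_1=0\}$ or $\{x_1=x_2\}$, folding acts by $\psi\mapsto1_{H^+}(\psi-\psi\circ\Theta)$. These two folds give $Fx_1^+\in\mathcal S$, and then $F\,\Gamma(x_1,x_2)\in\mathcal S$. The last function is a fundamental solution of $-\partial_1\partial_2(\partial_1+\partial_2)\partial_3\cdots\partial_d$. Hence $C_c^\infty(\R^d)\subset\mathcal S$.

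By symmetry, $\mathcal N$ contains all fields $\partial_j\psi\,e_i-\partial_i\psi\,e_j$ with $\psi\in C_c^\infty(\R^d)$. The orthogonal complement of these fields in $L^2$ consists of the curl free fields. So their closed span is the space of divergence free fields.

\emph{Case} (F). Let $\mathcal S=\{\psi\in H^1_{\rm loc}:\partial\psi\in\mathcal N\}$, a closed subspace of $H^1_{\rm loc}$. Every fold acts by $\psi\mapsto1_{H^+}(\psi-\psi\circ\Theta)$. We show by induction on $j$ that $\mathcal S$ contains every $H^1_{\rm loc}$ function of $(x_1,\dots,x_j)$.

Folding $x_1$ gives $x_1^+\in\mathcal S$, and convolution and closure give the case $j=1$. Assume the claim for some $j<d$. Then $F(x_1,\dots,x_{j-1})x_j^+\in\mathcal S$ for smooth $F$. Folding in $\{x_j=x_{j+1}\}$ gives $F\,\Gamma(x_j,x_{j+1})\in\mathcal S$. Convolving in the last two variables gives $F\,\psi(x_j,x_{j+1})\in\mathcal S$ for all $\psi\in C_c^\infty(\R^2)$. Such products span a dense subspace, which completes the induction.
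\end{proof}

\subsection{A central limit theorem}

\begin{proposition}\label{clt}
If $h$ is saturated, then $\xi(h^\eps)\Rightarrow N(0,\sigma^2\|h\|_D^2)$.
\end{proposition}

\begin{proof}
Put $M=\bE[\xi(h^\eps)\mid\G_\ell]$ and $\Sigma=\Var(\xi(h^\eps)\mid\G_\ell)$. Saturation says that $\bE M^2+\bE\Sigma\to\sigma^2\|h\|_D^2$. Together with the first part of \eqref{lower}, this forces
\[
\bE M^2+\bE\big|\Sigma-\sigma^2\|h\|_D^2\big|=o_{\eps,\ell}(1).
\]
Given $\G_\ell$, the variable $\xi(h^\eps)-M$ is a sum of independent centered variables $W_B$, one for each box. The Lindeberg replacement bound gives
\[
\bE\Big|\bE\big[e^{it(\xi(h^\eps)-M)}\mid\G_\ell\big]-e^{-t^2\Sigma/2}\Big|\le C|t|^3\sum_B\bE|W_B|^3\le C_\ell|t|^3\sum_b|h_b^\eps|^3 .
\]
The right side tends to zero with $\eps$. Letting $\ell\to\infty$ finishes the proof.
\end{proof}

\subsection{Proofs of Theorems \ref{T3} and \ref{T4}}

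We use that $\|\nabla\varphi_\eps-(\partial\varphi)^\eps\|\to0$ for $\varphi\in C_c^\infty(D)$.

\begin{proof}[Proof of Theorem \ref{T3}]
Suppose first that $f$ is a trigonometric polynomial. Part (ii) is then Propositions \ref{span} and \ref{clt} in case (D), with $v_{\rm D}=\sigma^2$.

For (i), take case (F) and $h=\partial\varphi$. The same propositions give $Y(h^\eps)\Rightarrow N(0,\sigma^2\|h\|_D^2)$, and we transfer this to the spins. Let $g_b=g(N_b)$ and $\tilde g_b=-\widehat{P^2}(N_b)$. For real $t$, a Taylor expansion on each edge and \eqref{duality} give
\[
\la e^{tX_f(h^\eps)}\ra=(1+o(1))\,\E\prod_b\Big(1-ith_b^\eps g_b+\frac{t^2}2(h_b^\eps)^2\tilde g_b\Big).
\]
The squared modulus of the $b$th factor is $\widehat A_b(N_b)$, for a polynomial $A_b$ that equals $1+O((h_b^\eps)^2)$ on the circle. By \eqref{duality} the product is bounded in $L^2$.

The moments of $N_b$ are bounded and $\sum_b|h_b^\eps|^3\to0$. The product therefore equals
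\[
\exp\Big(-itY(h^\eps)+\frac{t^2}2\sum_b(h_b^\eps)^2(g_b^2+\tilde g_b)+o(1)\Big),
\]
with an error that tends to zero in probability. Here $g_b^2+\tilde g_b=\widehat p(N_b)$, so Lemma \ref{lln} applies. We conclude that
\[
\la e^{tX_f(h^\eps)}\ra\to\exp\Big(\frac{t^2}2(\bar p-\sigma^2)\|h\|_D^2\Big).
\]
This proves (i), including convergence of the variance, with $v_{\rm F}=\bar p-\sigma^2$.

For general $f$, take odd trigonometric polynomials $f_m\to f$ in $L^2$. The test fields have compact support in $D$. So Proposition \ref{odd} bounds the $L^2$ norm of $X_f-X_{f_m}$ by $C\|f-f_m\|_{L^2}$, uniformly for small $\eps$. Hence the constants for $f_m$ converge, and both assertions pass to the limit.

Finally let $f(s)=s$, and let $h\in C_c^\infty(D;\R^d)$. Up to an error that vanishes in $L^2$, $X(h^\eps)$ is the sum over even sites $x$ of
\[
\eps^{d/2}\sum_ih_i(\eps x)\big(\eta_{(x-e_i,x)}+\eta_{(x,x+e_i)}\big).
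\]
Condition on the odd spins. These terms become independent, and each $\theta(x)$ has a density bounded below. As a function of $\theta(x)$, the displayed term is piecewise constant. It has jumps of size $2\pi\eps^{d/2}|h_i(\eps x)|$ at the antipodes of the neighboring spins. With probability bounded below these $2d$ points are at mutual distance at least $1/d$, and the conditional variance is then at least $c\eps^d|h(\eps x)|^2$. Summing over $x$ shows that $v_{\rm F},v_{\rm D}>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Take case (D) with $f=\sin$, so that $a=a_1$. Applying \eqref{cov} to a constant field in a cube shows that $\kappa$ exists and equals $\beta a-\beta^2\sigma^2$.

Consider the fields $h=h_0|_D+\partial\varphi$, where $h_0\in L^2(\R^d;\R^d)$ is divergence free and $\varphi\in C_c^\infty(D)$. For these $\Pi h=\partial\varphi$, and we claim that they are dense in $L^2(D;\R^d)$. Let $k$ be orthogonal to all of them. Its extension by zero is then $\partial\psi$ for some $\psi\in H^1_{\rm loc}(\R^d)$. This $\psi$ is constant on the connected set $\R^d\setminus\overline D$, so we may take $\psi\in H_0^1(D)$. Orthogonality to all $\partial\varphi$ now gives $k=0$. By \eqref{cov}, it suffices to treat fields of this form.

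Let $U(t)=\exp(iX_{\sin}(h_0^\eps+t\nabla\varphi_\eps))$. By \eqref{ward},
\[
\frac d{dt}\la U(t)\ra=-\frac1\beta\Big\la U(t)\sum_b\nabla\varphi_\eps(b)\big(h_{0,b}^\eps+t\nabla\varphi_\eps(b)\big)\cos\eta_b\Big\ra .
\]
We have $\int h_0\cdot\partial\varphi=0$. So, by Lemma \ref{lln} and polarization, the sum tends to $at\|\partial\varphi\|_D^2$ in $L^1$, uniformly for $t\in[0,1]$. Propositions \ref{span} and \ref{clt} give the limit of $\la U(0)\ra$. Integrating in $t$, we obtain
\[
\la U(1)\ra\to\exp\Big(-\frac{\sigma^2}2\|h_0\|_D^2-\frac a{2\beta}\|\partial\varphi\|_D^2\Big).
\]
Applied to multiples of $h$, this is the first assertion.

For the second, the Fourier expansion of $w$ gives
\[
\E\, e^{i\sum_bh_b^\eps n_b}=\Big\la\exp\Big(\beta\sum_b\big[\cos(\eta_b+h_b^\eps)-\cos\eta_b\big]\Big)\Big\ra .
\]
The exponent on the right is
\[-\beta X_{\sin}(h^\eps)-\frac\beta2\sum_b(h_b^\eps)^2\cos\eta_b+o(1),\]
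with an error uniform in $\theta$. The left side is at most one for every $h$. Using this for $2h$ shows that the exponential is bounded in $L^2$. By the first assertion and Lemma \ref{lln}, the right side thus converges to
\[
\exp\Big(\tfrac12\big[(\beta a-\kappa)\|h\|_D^2+\kappa\|\Pi h\|_D^2-\beta a\|h\|_D^2\big]\Big)=\exp\Big(-\frac\kappa2\|h-\Pi h\|_D^2\Big).\qedhere
\]
\end{proof}

\section{Open Questions and Future Work}\label{open}

\subsection{Gradient test fields with Dirichlet boundary conditions}

We have not proved that $X(\nabla\varphi_\eps)$ converges at fixed $\beta$ under Dirichlet boundary conditions. Theorem \ref{T3} gives convergence if the boundary condition is made free, and Theorem \ref{T4} gives it if $\eta$ is replaced by $\sin\eta$. In the remaining case, Theorem \ref{T1} only shows that after multiplication by $\sqrt\beta$ every subsequential limit is within $C/\beta$ of a Gaussian law.

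The obstacle is that Lemma \ref{compare} is one-sided. For $f=\sin$ the Ward identity supplies the opposite bound, but we know no substitute for general $f$. Suppose that the free and Dirichlet infinite volume laws of $\eta$ agree. We then conjecture that, in the setting of Theorem \ref{T4} and for $h\in C_c^\infty(D;\R^d)$,
\[
X(h^\eps)\Rightarrow N\big(0,v_{\rm D}\|h-\Pi h\|_D^2+v_{\rm F}\|\Pi h\|_D^2\big).
\]

\subsection{Rates at fixed temperature}

The constants in Theorems \ref{T3} and \ref{T4} come from superadditivity. The proofs give no rate of convergence in $\eps$, and they do not determine the temperatures at which $\kappa>0$. A rate for $\sigma_\ell^2\to\sigma^2$ would be a first step toward quantitative versions.

\end{document}
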